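\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\QI}{\mathrm{QI}}
\newcommand{\asdim}{\operatorname{asdim}}

\title[Quasi-isometries of the Weil--Petersson metric]
{On the failure of quasi-isometric rigidity for the Weil--Petersson metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the large-scale geometry of the Weil--Petersson metric on the
Teichm\"uller space of a surface $S$, or equivalently that of the pants graph
of $S$. We show that if $S$ is the sphere with five punctures or the torus with
two punctures, then these spaces are quasi-isometric to the right-angled
Fuchsian buildings of countably infinite thickness. Hence their quasi-isometry
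group contains every countable group, although the ideal triangulation graph,
the curve complex and the Teichm\"uller metric of the same surfaces are
quasi-isometrically rigid. The proof rests on a characterization of the
N\"obeling curve up to quasisymmetry.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a connected orientable surface of genus $g$ with $n\geq 1$ punctures,
and call $3g-3+n$ its {\it complexity}. We write $\PMod(S)$, $\Mod(S)$ and
$\Mod^*(S)$ for its pure, ordinary and extended mapping class groups.

The {\it ideal triangulation graph} $T(S)$ has a vertex for each isotopy class
of ideal triangulations and an edge for each flip. The {\it pants graph} $P(S)$
has a vertex for each isotopy class of pants decompositions and an edge for each
replacement of a curve by one that crosses it minimally. Up to quasi-isometry,
$P(S)$ is obtained from $T(S)$ by giving length one to the powers of Dehn
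twists. More precisely, $\Mod(S)$ has finitely many orbits of edges in $P(S)$,
and its vertex stabilizers are virtually generated by commuting twists. So $P(S)$
is quasi-isometric to $\Mod(S)$ with the word metric given by a finite generating
set together with all powers of one twist from each conjugacy class. By a theorem
of Brock \cite{Brock}, $P(S)$ is also quasi-isometric to the Teichm\"uller space
of $S$ with the Weil--Petersson metric.

Korkmaz and Papadopoulos \cite{KP} proved that, with a few small exceptions, the
automorphism group of $T(S)$ is $\Mod^*(S)$, and that $T(S)$ is not Gromov
hyperbolic. The first result is an instance of Ivanov's metaconjecture
\cite{Ivanov}, which predicts that the symmetries of any sufficiently rich object
attached to $S$ are mapping classes. Margalit \cite{Margalit} proved the
corresponding result for $P(S)$, and Masur and Wolf \cite{MW} proved it for the
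Weil--Petersson metric.

The large-scale form of the metaconjecture concerns the group $\QI(X)$ of
quasi-isometries of a space $X$ modulo finite distance. Say that a space $X$ on
which $\Mod^*(S)$ acts is {\it rigid} if the image of $\Mod^*(S)$ has finite
index in $\QI(X)$. In every complexity $\geq 2$, rigidity is known for the
mapping class group, and hence for $T(S)$ \cite{BKMM,Ham}, for the curve complex
\cite{RS}, and for the Teichm\"uller metric \cite{BowT,EMR}. Bowditch
\cite{BowWP} proved it for $P(S)$ and the Weil--Petersson metric for all but
finitely many surfaces. His proof relies on flats. It does not apply in
complexity two, where $P(S)$ is Gromov hyperbolic by a theorem of Brock and Farb
\cite{BF}. We show that rigidity fails in this case, and we identify the
quasi-isometry type.

For $m\geq 5$, let
\[A_m=\langle\, T_i,\ i\in\mathbb Z/m \mid [T_i,T_{i+1}]=1\,\rangle .\]
Let $\Pi$ be the regular right-angled hyperbolic $m$-gon. Let $I_m$ be the
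quotient of $A_m\times \Pi$ in which $(h,x)$ is identified with $(hT_i^a,x)$ for
all $a\in\mathbb Z$ and all $x$ on the $i$-th side. This is the {\it right-angled
Fuchsian building} in which every side lies on countably infinitely many
$m$-gons. It is a $\mathrm{CAT}(-1)$ space (see \cite{Davis}). We prove the
following.

\begin{theorem}\label{th:main}
Let $S$ be the sphere with five punctures or the torus with two punctures. Then
$P(S)$, and hence the Teichm\"uller space of $S$ with the Weil--Petersson metric,
is quasi-isometric to $I_m$ for every $m\geq 5$.
\end{theorem}

In particular the buildings $I_m$ are all quasi-isometric to each other. By
contrast, Bourdon and Pajot \cite{BP} showed that for thick buildings of this kind
with finite thickness, every quasi-isometry is at finite distance from an isometry.

\begin{theorem}\label{th:flexible}
Let $S$ be as in Theorem \ref{th:main}. The quasi-isometry group of $P(S)$, and
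that of the Weil--Petersson metric, contains the group of all permutations of a
countably infinite set. It is therefore uncountable and contains every countable
group, and these spaces are not rigid.
\end{theorem}

\begin{proof}
Each element of $A_5$ is a reduced product of syllables $T_i^a$, $a\neq0$, unique
up to exchanging consecutive commuting syllables. Given a permutation of
$\mathbb Z\setminus\{0\}$, apply it to the exponents of all the syllables $T_1^a$.
This bijection of $A_5$ permutes the cosets of each $\langle T_i\rangle$, so it
defines an isometry of $I_5$. The isometry preserves the wall fixed by $T_1$, and
permutes its complementary components by the given permutation. Each component
contains points arbitrarily far from the wall, so we get an injective
homomorphism into $\QI(I_5)$. Now apply Theorem \ref{th:main}.
\end{proof}

Theorem \ref{th:main} is deduced from a uniformization theorem for boundaries.
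An {\it $r$-chain} in a metric space is a finite sequence of points in which
consecutive points are at distance at most $r$. Balls are closed. We call a
bounded, complete, separable metric space $Z$ with more than one point a
{\it uniform N\"obeling curve} if it has the following two properties.
\begin{enumerate}
\item[(D)] There is $C$ such that, for every $r>0$, one can color $Z$ with two
colors so that every monochromatic $r$-chain has diameter at most $Cr$.
\item[(A)] For every $\eta>0$ there is $c>0$ such that, for every
$\varepsilon>0$, there is $N$ with the following property. If $F\subset Z$ is
finite, $0<r\leq \operatorname{diam}Z$ and $d(x,y)\leq r$, then there is an
$\varepsilon r$-chain with at most $N$ steps from $B(x,\eta r)$ to $B(y,\eta r)$,
which lies in $B(x,r/c)$ and stays at distance at least $cr$ from $F$.
\end{enumerate}
Property (D) says that the capacity dimension is at most one. Property (A) says
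that points can be joined while avoiding any finite set, with constants that do
not depend on that set.

A homeomorphism $f$ is a {\it power quasisymmetry} if there are $C,\alpha\geq 1$
such that $d(x,y)=t\,d(x,z)$ implies
$d(fx,fy)\leq C\max(t^\alpha,t^{1/\alpha})\,d(fx,fz)$.

\begin{theorem}\label{th:uniform}
There is a power quasisymmetry between any two uniform N\"obeling curves.
\end{theorem}

To pass from boundaries to spaces we shall use the following result of Bonk and
Schramm. It does not require local compactness.

\begin{theorem}[{\cite[Theorems 7.4 and 8.2]{BS}}]\label{th:BS}
Let $X$ and $X'$ be geodesic hyperbolic spaces in which every point is uniformly
close to a uniform rough geodesic ray from the base point. If there is a power
quasisymmetry between their boundaries, equipped with visual metrics, then $X$
and $X'$ are quasi-isometric.
\end{theorem}

Theorem \ref{th:uniform} is a metric counterpart of the topological
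characterization of the N\"obeling curve by Kawamura, Levin and Tymchatyn
\cite{KLT}. Our general scheme is to refine partitions of two spaces alternately
and to connect their pieces by tunnels. It comes from the topological theory of
Menger and N\"obeling spaces \cite{Anderson,Bestvina,KLT,Nagorko}. The difficulty
in the metric setting is that each refinement worsens the constants. The new
point is Proposition \ref{prop:log}: if the scale may vary from place to place,
then a partition of combinatorial width $2^m$ can be copied in the other space
with width $O(m)$. This gain absorbs all the losses.

We note the following about other cases.
\begin{enumerate}[$\bullet$]
\item In complexity one, $P(S)$ is the Farey graph. It fails to be rigid for the
elementary reason that it is quasi-isometric to a tree. The spaces in Theorem
\ref{th:main} have connected boundary.
\item The boundary of the curve complex of the five-punctured sphere is
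homeomorphic to the N\"obeling curve, by Hensel and Przytycki \cite{HP}. It is
not a uniform N\"obeling curve, since otherwise our proof would contradict
\cite{RS}. So the uniformity in the definition cannot be replaced by topological
assumptions.
\item We prove nothing about the surfaces of higher complexity that are left out
in \cite{BowWP}.
\end{enumerate}

\section{Chains and gauges}

In this section and the next, $Z$ is a countable dense subset of a uniform
N\"obeling curve of diameter $1$. It still satisfies (D) and (A). A
{\it constant} is a positive number depending only on $Z$, and {\it bounded}
means bounded by a constant.

\begin{lemma}\label{lem:chains}
There are constants $K'\geq K\geq 10$ and a function $N(\varepsilon)$ such that
the following hold for all $0<r\leq1$, all $\varepsilon>0$ and all finite
$F\subset Z$.
\begin{enumerate}
\item Every ball of radius $r$ contains a point at distance at least $r/K$
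from $F$.
\item If $d(x,y)\leq r$, then $x$ and $y$ are joined in $B(x,Kr)$ by an
$\varepsilon r$-chain with at most $N(\varepsilon)$ steps.
\item Let $x_0,\dots,x_l$ be an $r$-chain whose endpoints are at distance at
least $r/K$ from $F$. Then there is an $\varepsilon r$-chain with the same
endpoints that stays at distance at least $r/K'$ from $F$. It is a concatenation
of $l$ chains with at most $N(\varepsilon)$ steps each, the $i$-th of which lies
in $B(x_i,K'r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply (A) with $x=y$ and $\eta=1$. For (2), property (A) with
$\eta=\varepsilon=1/2$ joins points at distance at most $r$ by an $r/2$-chain
with a bounded number $N_0$ of steps. Iterating this gives arbitrarily fine
chains in $B(x,2N_0r)$.

For (3), use (1) to move each interior $x_i$ by at most $r$, so that it is at
distance at least $r/K$ from $F$. Apply (A) to consecutive points, at scale
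$\min(3r,1)$ and with $\eta=1/(6K^2)$. Then use (2) to join these points to the
ends of the chain obtained. The two added pieces lie in balls of radius $r/(2K)$
about these points.
\end{proof}

These constructions are local. Hence (1) and (3) also hold for an infinite set
$F$ that meets each ball of radius $10K'r$ in a finite set.

All graphs are simple and countable, and their edges have length one. A
{\it graph map} sends adjacent vertices to adjacent or equal vertices. It is
{\it monotone} if every vertex and every edge of the target is the image of a
vertex or an edge, and if the preimage of each vertex spans a connected subgraph.
Its {\it width} is the supremum of the intrinsic diameters of these subgraphs.
A composition of monotone maps is monotone.

A {\it gauge} is a $\kappa$-Lipschitz function $s:Z\to(0,1]$, where $\kappa$ is a
small constant. We denote by $Z_s$ the graph with vertex set $Z$ in which
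distinct points $x,y$ are adjacent if $d(x,y)\leq\min(s(x),s(y))$.

We shall repeatedly work in balls $B(x,Cs(x))$, where $C$ is one of finitely many
constants that are determined without reference to $\kappa$. We take $\kappa$ so
small that $s$ varies by a factor of at most $2$ on all these balls. In such a
ball we write $s$ for the value of $s$ at any of its points, and we absorb the
resulting factors of $2$ into the constants. Thus a bounded distance in $Z_s$
amounts, by Lemma \ref{lem:chains}(2), to a distance in $Z$ that is a bounded
multiple of $s$.

The next lemma allows us to draw any graph in $Z$.

\begin{lemma}\label{lem:embed}
There are constants $c_0,C$ and a function $N'(\varepsilon)$ with the following
property. Let $s$ be a gauge, let $h:G\to Z_s$ be a graph map and let
$\varepsilon>0$. Then there are a point $e(a)\in B(h(a),s)$ for each vertex $a$,
and an $\varepsilon s$-chain $E_{ab}\subset B(h(a),Cs)$ from $e(a)$ to $e(b)$
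with at most $N'(\varepsilon)$ steps for each edge $ab$, such that the chains of
edges with no common vertex are at distance at least $c_0s$ from each other.
\end{lemma}

\begin{proof}
Enumerate the vertices and edges, with each edge after its endpoints, and make
the choices one at a time. At each stage only finitely many points have been
used. Put $c_1=1/K$, $c_2=c_1/(2K')$ and $c_0=c_2/K'^2$. We ensure that the
points $e(a)$ are $c_1s$ apart from each other, and $c_2s$ apart from the chains
of the edges not containing $a$.

For a new vertex, use Lemma \ref{lem:chains}(1) with $F$ the set of all points
used so far. For a new edge $ab$, first join $e(a)$ to $e(b)$ by a $c_1s$-chain.
Apply Lemma \ref{lem:chains}(3) at scale $c_1s$, with $F$ the set of earlier
vertex points other than $e(a)$ and $e(b)$. This gives a $(c_2s/K')$-chain at
distance at least $2c_2s$ from $F$. Apply it again at scale $c_2s/K'$, with $F$
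the union of the earlier chains of edges disjoint from $ab$. The chain moves by
at most $c_2s$, and is now at distance at least $c_0s$ from that union.
\end{proof}

Property (D) is used only through the following lemma. Its proof is the usual
factorization through a nerve (compare \cite{LS}).

\begin{lemma}\label{lem:smooth}
There is a constant $C$ with the following property. Let $s$ be a gauge and let
$\varphi_0$ be any map from $Z$ to a connected metric graph $\Gamma$. Then there
is a map $\varphi:Z\to\Gamma$ such that, whenever $\varphi_0(B(x,Cs))$ has
diameter at most $\omega$, we have
\[d(\varphi(x),\varphi_0(x))\leq2\omega,\qquad
d(\varphi(x),\varphi(y))\leq C\omega\, d(x,y)/s\quad\text{for }y\in B(x,s/100).\]
\end{lemma}

\begin{proof}
We first color $Z$ red and blue so that monochromatic paths in $Z_s$ have
diameter at most a bounded multiple of $s$. Let $C_D$ be the constant in (D),
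and put $\Lambda=C_D+2$ and $r_j=\Lambda^{1-j}$. Color
$Z(j)=\{\Lambda^{-j-1}<s\leq\Lambda^{-j}\}$ using (D) at scale $r_j$.

Consider a monochromatic path starting at $x$, for as long as it stays in
$B(x,2\Lambda^4s(x))$. It meets at most two consecutive sets $Z(j)$ and $Z(j+1)$,
and its steps have size at most $r_{j+1}$. Each of its runs in $Z(j+1)$ has
diameter at most $C_Dr_{j+1}$. Therefore its points in $Z(j)$ form an
$r_j$-chain, and the path has diameter at most $\Lambda r_j\leq\Lambda^4s(x)$.
In particular it never leaves that ball.

Call a component of the red or of the blue subgraph of $Z_s$ a {\it piece}.
Choose in each piece $Q$ a point $x_Q$, and choose a geodesic $[0,1]\to\Gamma$
from $\varphi_0(x_Q)$ to $\varphi_0(x_{Q'})$ for each red $Q$ and blue $Q'$. Let
$\tau(x)=\min(1,10\,d(x,\mathrm{red})/s(x))$. If $\tau(x)<1$, the red points
within $s/3$ of $x$ lie in a single piece $Q$. If $\tau(x)>0$, then $x$ lies in a
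blue piece $Q'$. Let $\varphi(x)$ be the point with parameter $\tau(x)$ on the
corresponding geodesic; this also makes sense when $\tau(x)$ is $0$ or $1$. If
$d(x,y)\leq s/100$, then $|\tau(x)-\tau(y)|\leq 20\,d(x,y)/s<1$, and $\varphi(x)$
and $\varphi(y)$ are computed on the same geodesic. Both estimates follow.
\end{proof}

\section{Tunnels and monotone maps}

We first show that any graph lying over $Z_s$ with small fibers is a monotone
quotient of $Z$ at a finer scale.

\begin{proposition}\label{prop:tunnel}
There is a constant $A\geq1$, independent of $\kappa$, such that for every
$B\geq1$ there are $\lambda\leq 1/(10B)$ and $L$ with the following property. Let
$s$ be a gauge and let $p:\Gamma\to Z_s$ be monotone of width at most $4$. Then
there are a monotone map $v:Z_{\lambda s}\to\Gamma$ of width at most $L$, and a
point $z_a\in Z$ for each vertex $a$ of $\Gamma$, such that:
\begin{enumerate}
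\item $d(x,pv(x))\leq As(x)$ for all $x$;
\item $v=a$ on $B(z_a,B\lambda s)$;
\item for each edge $ab$ there is a path of length at most $L$ from $z_a$ to
$z_b$ in $Z_{\lambda s}$, on whose $B\lambda s$-neighborhood $v$ takes only the
values $a$ and $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
We regard $\Gamma$ as a metric graph. Its universal cover $\widetilde\Gamma$ is a
tree. The letters $a,b$ denote vertices of $\Gamma$, and we put
$\epsilon=1/1000$. The constants in Steps 1 to 3 do not depend on $B$ or on
$\kappa$.

\medskip\noindent{\bf Step 1. A map with an approximate section.}
Let $G$ be obtained by cutting each edge of $\Gamma$ into $1000$ equal parts. Map
each vertex of $G$ to the image under $p$ of a nearest vertex of $\Gamma$. Apply
Lemma \ref{lem:embed} to this graph map, with $\varepsilon=c_0/(100K)$.

If $x$ is within $c_0s/10$ of the chain of some edge of $G$, let $\varphi_0(x)$
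be an endpoint of such an edge. Otherwise let $\varphi_0(x)$ be any vertex in
$p^{-1}(x)$. Since $p$ is monotone of bounded width, $\varphi_0$ has bounded
oscillation on balls of radius $s$. On the $c_0s/10$-neighborhood of the chain of
an edge of $G$, the values of $\varphi_0$ lie within $\epsilon$ of that edge.

Apply Lemma \ref{lem:smooth} with a small constant multiple of $s$ as the gauge.
We get a map $\varphi:Z\to\Gamma$ at bounded distance from $\varphi_0$, which is
Lipschitz at small scales with a constant that is a bounded multiple of $1/s$. On
the $c_0s/20$-neighborhood of the chain of an edge of $G$, its values lie within
$7\epsilon$ of that edge.

Choose a constant $\theta$ such that, for $\sigma=\theta s$, the map $\varphi$
varies by at most $\epsilon$ on each ball of radius $100KK'C\sigma$. Here $C$ is
the constant of Lemma \ref{lem:embed}. Concatenate the chains along an edge $ab$
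of $\Gamma$ and refine them by Lemma \ref{lem:chains}(2). This gives a path
$E_{ab}$ of bounded length in $Z_\sigma$ from $e(a)$ to $e(b)$, along which
$\varphi$ stays within $10\epsilon$ of the edge $ab$. Moreover
$d(\varphi(e(a)),a)\leq10\epsilon$.

\medskip\noindent{\bf Step 2. Tunnels.}
Along any path in $Z_\sigma$ we can lift $\varphi$ to $\widetilde\Gamma$. Let $x$
be a point with $d(\varphi(x),a)\leq1/5$ for some vertex $a$, and fix a lift
$\tilde a$ of $a$. There is a path $\gamma_x$ of bounded length in $Z_\sigma$
from $x$ to $e(a)$ along which the lift $\tilde\varphi$ starts within $1/5$ of
$\tilde a$ and ends within $10\epsilon$ of {\it the same} vertex $\tilde a$.
Indeed, take any path of bounded length from $x$ to $e(a)$. Its lift ends near
some lift $\tilde a'$ of $a$, at bounded distance from $\tilde a$. Then append
the paths $E_{bb'}$ corresponding to the edges of the geodesic from $\tilde a'$
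to $\tilde a$.

Apply Lemma \ref{lem:embed}, with the gauge $\sigma$, to the disjoint union of
all the paths $\gamma_x$. The fineness $\varepsilon$ is a constant that will be
specified shortly. We get for each $x$ a chain $J_x$ of bounded length, which we
call a {\it core}. It starts within $\sigma$ of $x$ and ends within $\sigma$ of
$e(a)$. Distinct cores are $c_0\sigma$ apart, and so are the parts of a core that
come from disjoint edges of $\gamma_x$. Consequently $\tilde\varphi$ extends to a
well-defined lift of $\varphi$ on the $c_0\sigma/10$-neighborhood $U_x$ of $J_x$.
The sets $U_x$ are disjoint. On $U_x$ we have
$d(\tilde\varphi,\tilde a)\leq\omega$, for a constant $\omega$ that does not
depend on $\varepsilon$.

Choose a constant $\beta>0$ with $\beta\log(10K')\leq\epsilon$, and put
\[r_1=\frac{c_0\sigma}{1000K'^2},\qquad r_2=\frac{r_1}{10K'},\qquad
r_3=e^{-\omega/\beta}r_2 .\]
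We take $\varepsilon$ so small that the steps of the cores have size at most
$r_3/K$. For $y\in U_x$, with the $r_i$ evaluated at $x$, define
\[\psi(y)=\max\Bigl\{0,\ \omega+\beta\log\frac{d(y,J_x)}{r_2}\Bigr\}.\]
Let $\widetilde\Phi(y)$ be the nearest point to $\tilde\varphi(y)$ in the ball
$B(\tilde a,\psi(y))$ of the tree, and let $\Phi(y)$ be its image in $\Gamma$.
Outside the sets $U_x$, put $\Phi=\varphi$. Then:
\begin{enumerate}[$\bullet$]
\item $\Phi=a$ on the $r_3$-neighborhood of $J_x$;
\item $\Phi=\varphi$ outside the $r_2$-neighborhoods of the cores;
\item $d(\Phi,\varphi)\leq\omega$, and $\Phi$ is Lipschitz at small scales with a
constant that is a bounded multiple of $1/s$.
\end{enumerate}

Call a point {\it free} if it is at distance at least $r_1/K$ from all the cores.
By Lemma \ref{lem:chains}(1), every ball of radius $r_1$ contains a free point.
Let $z_a$ be a free point within $r_1$ of $e(a)$.

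\medskip\noindent{\bf Step 3. Connecting the fibers.}
Write $y\sim_b y'$ if, for each $\varepsilon'>0$, the points $y$ and $y'$ are
joined by an $\varepsilon's$-chain along which $d(\Phi,b)\leq1/3$ and whose
number of steps is bounded in terms of $\varepsilon'$. We claim that
\begin{equation}\label{eq:connect}
d(\Phi(y),b)\leq 1/10\quad\Longrightarrow\quad y\sim_b z_b .
\end{equation}

\noindent{\it Case 1: $y$ is free.} In this case we prove $y\sim_b z_b$ under the
weaker assumption $d(\varphi(y),b)\leq1/5$, which ensures that the core $J_y$ is
defined.

Two free points at distance at most $10\sigma$ are joined, by Lemma
\ref{lem:chains}(2) and (3) at scale $r_1$, by fine chains that avoid the
$r_2$-neighborhoods of all the cores. Along these chains $\Phi=\varphi$, and this
map varies by at most $\epsilon$. So we can go from $y$ to a free point within
$r_1$ of the initial point of $J_y$. On the $2Kr_1$-ball about that initial point,
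$\tilde\varphi$ is within $1/5+\epsilon$ of $\tilde b$. Hence so is
$\widetilde\Phi$, which lies between $\tilde b$ and $\tilde\varphi$. We can
therefore enter $J_y$ by Lemma \ref{lem:chains}(2). We then travel along a
refinement of $J_y$, on which $\Phi=b$. Finally we leave $J_y$ at its other end
in the same way, and go to $z_b$.

\smallskip\noindent{\it Case 2: $y$ is not free.} Then $y$ is within $r_1/K$ of a
unique core $J_x$. Let $\tilde a$ be the vertex used for that core. If
$d(y,J_x)<r_3/K$, first use Lemma \ref{lem:chains}(1) and (2) at scale $r_3$ to
move $y$ to a point at distance at least $r_3/K$ from $J_x$. During this move
$\psi\leq\epsilon$, so $\Phi$ changes by at most $\epsilon$. We may thus assume
that $\rho=d(y,J_x)$ lies between $r_3/K$ and $r_1$, and that
$d(\Phi(y),b)\leq1/10+\epsilon$.

Let $\mathrm{pr}$ be the projection of the tree onto $B(\tilde a,\psi(y))$, and
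let $q=\widetilde\Phi(y)=\mathrm{pr}\,\tilde\varphi(y)$. Let $y_0$ be a nearest
point to $y$ on $J_x$. Follow $J_x$ from $y_0$ toward its terminal point, up to
the first point $y_1$ with
\[d(\tilde\varphi(y_1),\tilde a)\leq\psi(y)+20\epsilon .\]
The terminal point satisfies this inequality, so $y_1$ exists. Until $y_1$ is
reached, each step of $\tilde\varphi$ has length at most $\epsilon$ and starts at
distance more than $20\epsilon$ from the ball. Since $\widetilde\Gamma$ is a
tree, $\mathrm{pr}\,\tilde\varphi$ is constant from $y_0$ to $y_1$. Its value is
within $\epsilon$ of $q$, and so $d(\tilde\varphi(y_1),q)\leq21\epsilon$.

Let $y_2$ be a free point within $r_1$ of $y_1$. Form a $\rho$-chain of bounded
length that goes from $y$ to $y_0$, then along $J_x$ to $y_1$, and then to $y_2$
by Lemma \ref{lem:chains}(2). Apply Lemma \ref{lem:chains}(3) to it at scale
$\rho$, with $F=J_x$. The new chain lies in $U_x$.

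On the part of the new chain that follows $J_x$, the distance to $J_x$ is between
$\rho/K'$ and $2K'\rho$. There $|\psi-\psi(y)|\leq\epsilon$, so $\widetilde\Phi$
stays within $3\epsilon$ of $q$. On the remaining part,
$\psi\geq\psi(y)-\epsilon$, and $\tilde\varphi$ is within $\epsilon$ of
$\tilde\varphi(y_1)$. There $d(\widetilde\Phi,\tilde\varphi)\leq22\epsilon$, so
$\widetilde\Phi$ stays within $44\epsilon$ of $q$. Thus $y\sim_b y_2$ and
$d(\varphi(y_2),b)\leq1/5$, and Case 1 applies to $y_2$. This proves
\eqref{eq:connect}.

\medskip\noindent{\bf Step 4. The monotone map.}
Choose $\lambda\leq1/(10B)$ so small that $\Phi$ varies by at most $\epsilon$ on
balls of radius $2B\lambda s$. From now on, bounds may depend on $B$.

Let $V_b$ be the set of points joined to $z_b$ in $Z_{\lambda s}$ by a path of
length at most $L_0$ along which $d(\Phi,b)\leq1/3$. These sets are connected and
pairwise disjoint. By \eqref{eq:connect}, a suitable bounded $L_0$ makes $V_b$
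contain every point where $d(\Phi,b)\leq1/10$. Put $v=b$ on $V_b$. Every vertex of
$Z_{\lambda s}$ is at bounded distance from $\bigcup V_b$. Define $v$ by
induction on this distance, giving each vertex the value of a neighbor that is
closer to $\bigcup V_b$. The fibers of $v$ are then connected and of bounded
diameter.

If $y\notin\bigcup V_b$, then $\Phi(y)$ lies in the interior of an edge $ab$.
Along any path from $y$, the value of $\Phi$ stays in this edge until the path
first meets $\bigcup V_b$, so the path does so in $V_a$ or in $V_b$. Thus $v(y)$
is always an endpoint of an edge containing $\Phi(y)$, and $v(y)=b$ whenever
$d(\Phi(y),b)\leq1/10$. It follows that $v$ is a graph map and that (2) holds.
Since $d(\Phi,\varphi_0)$ is bounded independently of $B$ and $\kappa$, we also
get (1).

Finally, apply Lemma \ref{lem:chains}(2) and (3) at scale $r_1$ to the path
$E_{ab}$, extended so that it runs from $z_a$ to $z_b$. This gives a path of
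bounded length in $Z_{\lambda s}$ on which $\Phi=\varphi$ stays within
$20\epsilon$ of the edge $ab$. That path satisfies (3), and it shows that $ab$ is
the image of an edge. Hence $v$ is monotone.
\end{proof}

We now allow fibers of any finite width. Since the new gauge may vary from place
to place, we can keep a copy of each intermediate graph at its own scale, and
these copies serve as shortcuts.

\begin{proposition}\label{prop:log}
There are constants $\lambda\leq1/10$ and $M$ with the following property. Let
$s$ be a gauge, let $m\geq1$, and let $p:H\to Z_s$ be monotone of width less than
$2^m$. Then there are a gauge $t$ with $\lambda^ms\leq t\leq s/10$ and a monotone
map $u:Z_t\to H$ of width at most $Mm$, such that
\[d(x,pu(x))\leq3As(x)\quad\text{for all }x\in Z.\]
\end{proposition}

\begin{proof}
Take $\lambda$ and $L$ from Proposition \ref{prop:tunnel} with $B=100KA/\kappa$,
and put $s_k=\lambda^ks$. We construct graphs $R_0,\dots,R_m$ and monotone maps
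\[p_k:R_k\to Z_{s_k},\qquad q_k:R_{k+1}\to R_k ,\]
such that each fiber of $p_k$ has a rooted spanning tree of depth less than
$2^{m-k}$. We start with $R_0=H$ and $p_0=p$.

Suppose that $R_k$ and $p_k$ are given, with $k<m$. In each spanning tree, delete
the edges that lead from depth $2^{m-k-1}-1$ to depth $2^{m-k-1}$. This cuts the
trees into {\it blocks}, which are rooted trees of depth less than $2^{m-k-1}$.
Write $[a]$ for the block of a vertex $a$. Let $\overline R_k$ be the graph of
blocks, two blocks being adjacent if some edge of $R_k$ joins them. Let
$\Gamma_k$ be the disjoint union of $R_k$ and $\overline R_k$, with an added edge
from $a$ to $[a]$ for each $a$.

The natural map $\Gamma_k\to Z_{s_k}$ is monotone. Its width is at most $4$,
because every vertex of a fiber is within distance $2$ of the block of the root.
Proposition \ref{prop:tunnel} gives a monotone map $v_k:Z_{s_{k+1}}\to\Gamma_k$,
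and in particular a point $z_a$ for each vertex $a$ of $R_k\subset\Gamma_k$. Let
\[R_{k+1}=\bigl\{(x,a)\in Z\times R_k\ :\ v_k(x)=a\ \text{ or }\ v_k(x)=[a]\bigr\}.\]
Two distinct pairs are adjacent if their first coordinates are equal or adjacent
in $Z_{s_{k+1}}$ and their second coordinates are equal or adjacent in $R_k$. Let
$p_{k+1}$ and $q_k$ be the two projections.

A fiber of $p_{k+1}$ is a single vertex or a copy of a block. Adjacent vertices
of $\Gamma_k$ represent subsets of $R_k$ that meet or are joined by an edge, so
$p_{k+1}$ is onto on edges. The fiber $q_k^{-1}(a)$ is a copy of
$v_k^{-1}\{a,[a]\}$, which is connected and has diameter at most $2L+1$. The map
$q_k$ is onto on edges because $v_k$ is. This completes the inductive step.

The fibers of $p_m$ are single vertices, so $p_m$ is an isomorphism. We use it to
identify $R_m$ with $Z_{s_m}$. Write $y_k$ for the image of $y\in Z$ in $R_k$, and
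put $u(y)=y_0$. Then $u:Z_{s_m}\to H$ is monotone. Summing the displacements
given by Proposition \ref{prop:tunnel}(1), we get
\begin{equation}\label{eq:drift}
d(y,p_k(y_k))\leq3As_k(y)\qquad(0\leq k\leq m).
\end{equation}
For $k=0$ this is the required inequality.

Let $\delta(y)$ be the distance from $y$ to the set $\{y':u(y')\neq u(y)\}$. This
is a $1$-Lipschitz function, so
\[t=\max\bigl(s_m,\ \min(s_1,\kappa\delta)\bigr)\]
is a gauge, and $s_m\leq t\leq s_1$. Suppose that $y,y'$ are adjacent in $Z_t$
and $u(y)\neq u(y')$. Then $\delta\leq t$ at both points, so $t=s_m$ at both
points, and they are adjacent in $Z_{s_m}$. Therefore $u:Z_t\to H$ is monotone.

It remains to bound its width. Fix a vertex $w$ of $H$. Write $y\approx y'$ if
$y$ and $y'$ are at bounded distance in the subgraph of $Z_t$ spanned by
$u^{-1}(w)$. Let $a$ and $b$ be vertices of $R_k$ lying over $w$, with $k<m$.

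By \eqref{eq:drift}, if $v_k$ takes only the values $a$ and $b$ on
$B(y,3As_{k+1})$, then $y_k\in\{a,b\}$, and so $u(y)=w$. Hence $u=w$ on the
$Bs_{k+1}/2$-neighborhood of $z_a$. When $a$ and $b$ are adjacent, the same holds
on the $Bs_{k+1}/2$-neighborhood of the path given by Proposition
\ref{prop:tunnel}(3). On the corresponding $Bs_{k+1}/4$-neighborhoods we have
$\kappa\delta\geq s_{k+1}$, hence $t\geq s_{k+1}$. This has two consequences.
\begin{enumerate}[(i)]
\item If $a$ and $b$ are adjacent, then $z_a\approx z_b$.
\item Let $a^*=(z_a,a)\in R_{k+1}$. If $k<m-1$, then $z_{a^*}\approx z_a$.
Indeed, $d(z_{a^*},z_a)\leq2As_{k+1}$ by Proposition \ref{prop:tunnel}(1), so
Lemma \ref{lem:chains}(2) joins these points by a path of bounded length in
$Z_{s_{k+1}}$ that lies in $B(z_a,Bs_{k+1}/4)$.
\end{enumerate}

Now let $u(y)=w$. The vertices $y_{k+1}$ and $(y_k)^*$ are joined in a fiber of
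$q_k$ by a path of length at most $2L+1$. For $k=m-1$ this gives
$y\approx z_{y_{m-1}}$. For $k<m-1$, together with (i) and (ii), it gives
$z_{y_{k+1}}\approx z_{y_k}$. So $y$ is joined to $z_w$ in the fiber by a path
whose length is a bounded multiple of $m$.
\end{proof}

\section{Proof of Theorem \ref{th:uniform}}

Rescale the two spaces so that they have diameter $1$, and choose countable
dense subsets $Z^0$ and $Z^1$. We use constants that are valid for both, and we
read the superscript of $Z^j$ modulo $2$. Fix $m$ with $Mm<2^m$.

Let $s_0$ and $s_1$ be the constant gauges equal to $1$ on $Z^0$ and $Z^1$. Both
associated graphs are complete and countably infinite, so there is an isomorphism
$u_0:Z^1_{s_1}\to Z^0_{s_0}$. By the choice of $m$, Proposition \ref{prop:log}
can be applied indefinitely, to the two spaces in turn. We obtain gauges $s_j$ on
$Z^j$ and monotone maps $u_j:Z^{j+1}_{s_{j+1}}\to Z^j_{s_j}$ of width less than
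$2^m$, with
\begin{equation}\label{eq:tower}
\lambda^ms_j\leq s_{j+2}\leq s_j/10,\qquad d(x,u_ju_{j+1}x)\leq3As_j(x).
\end{equation}

The points $x$ and $u_{j+1}u_{j+2}x$ are at bounded distance in
$Z^{j+1}_{s_{j+1}}$. Since $u_j$ is a graph map, $u_jx$ and $u_ju_{j+1}u_{j+2}x$
are at bounded distance in $Z^j_{s_j}$. The latter point is within $3As_j$ of
$u_{j+2}x$. Hence
\[d(u_jx,u_{j+2}x)\leq A's_j(u_jx),\]
where the constant $A'$, like $A$, does not depend on $\kappa$. By our convention
on $\kappa$, it follows that $s_{j+2}(u_{j+2}x)\leq s_j(u_jx)/5$.

Thus the maps $u_j$ with $j$ odd converge uniformly to a map $f$ from $Z^0$ to
the completion of $Z^1$, and $d(fx,u_jx)\leq2A's_j(u_jx)$. In the same way, the
maps $u_j$ with $j$ even converge to a map $f'$. Using again that the $u_j$ are
graph maps, we find a constant $A''$ such that
\begin{equation}\label{eq:modulus}
\begin{aligned}
d(x,y)<s_{j+1}(x)/2&\ \Longrightarrow\ d(fx,fy)\leq A''s_j(fx)&&(j\text{ odd}),\\
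d(x,y)<s_{j+1}(x)/2&\ \Longrightarrow\ d(f'x,f'y)\leq A''s_j(f'x)&&(j\text{ even}).
\end{aligned}
\end{equation}
Each $s_j$ has a positive infimum, and $\sup s_j\to0$. So $f$ and $f'$ are
uniformly continuous. They extend to the completions, where \eqref{eq:modulus}
still holds, and they are inverse to each other by \eqref{eq:tower}.

Fix $x$, and put $a_i=s_{2i}(x)$ and $b_i=s_{2i+1}(fx)$. Both sequences start at
$1$, and their consecutive ratios lie in $[\lambda^m,1/10]$. For $y\neq x$, define
$i$ and $i'$ by
\[a_{i+1}<d(x,y)\leq a_i,\qquad b_{i'+1}<d(fx,fy)\leq b_{i'} .\]
The two implications in \eqref{eq:modulus} bound $|i-i'|$. Hence $d(x,y)/a_i$ and
$d(fx,fy)/b_i$ both lie between two positive constants. For any two indices $i$
and $l$, the numbers $\log(a_i/a_l)$ and $\log(b_i/b_l)$ have the same sign and
are both comparable to $l-i$. It follows that $f$ is a power quasisymmetry. This
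completes the proof of Theorem \ref{th:uniform}. \qed

\section{Slabs and twists}

In this section we give criteria for (D) and (A). Let $X$ be a geodesic
hyperbolic space with base point $o$. We give $\partial X$ a visual metric $d$,
comparable to $e^{-\nu(\cdot|\cdot)_o}$ for some $\nu>0$. For
$\xi\in X\cup\partial X$, we write $\xi(u)$ for the point at time $u$ on a
uniform rough geodesic from $o$ to $\xi$.

Recall that $\asdim X\leq k$ means that, for every $R$, one can color $X$ with
$k+1$ colors so that the monochromatic $R$-chains have uniformly bounded
diameter. The next lemma is a converse, in dimension two, to an inequality of
Buyalo \cite{Buyalo}. We use Morita's theorem \cite{Morita} that
$\dim(Y\times[0,1])=\dim Y+1$ for every nonempty compact Hausdorff space $Y$.

\begin{lemma}\label{lem:dim}
If $\asdim X\leq2$, then $\partial X$ satisfies {\rm (D)}.
\end{lemma}

\begin{proof}
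Let $Y=\partial X\times\mathbb N$. Give the $k$-th copy of $\partial X$ the metric
$\min(1,e^{\nu k}d)$, and put distinct copies at distance $1$. Fix a
three-coloring of $X$ for some $R$ that is large compared with the hyperbolicity
constant. Given $L$, color $(\xi,k,t)\in Y\times[0,1]$ with the color of
$\xi(k+L+tL)$.

If $\tau$ is small enough in terms of $L$, then $\tau$-close points of
$Y\times[0,1]$ give $R$-close points of $X$. On the other hand, if $\xi(k+L+tL)$
and $\xi'(k+L+t'L)$ are at distance at most $D$, then $|t-t'|$ and
$e^{\nu k}d(\xi,\xi')$ are bounded by a quantity that depends only on $D$ and $L$
and tends to $0$ as $L\to\infty$. So we have:
\begin{enumerate}
\item[($*$)] for every $\theta>0$ there are $\tau>0$ and a three-coloring of
$Y\times[0,1]$ whose monochromatic $\tau$-chains have diameter at most $\theta$.
\end{enumerate}

Let $\overline Y$ be the compactification of $Y$ defined by its bounded uniformly
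continuous functions. Two subsets of $Y$ have disjoint closures in $\overline Y$
exactly when they are at positive distance. Since $[0,1]$ is compact, the same is
true for subsets of $Y\times[0,1]$ and their closures in $\overline Y\times[0,1]$.
In particular, every finite open cover of $\overline Y\times[0,1]$ has a positive
Lebesgue number on $Y\times[0,1]$.

Given such a cover, shrink it to an open cover whose closures lie in the original
members. Apply ($*$) with $\theta$ less than a Lebesgue number of the shrunken
cover. Assign each $\tau$-chain component of each color to a member that contains
it. Take the union of the components with the same color and the same assigned
member, and pass to closures. We get a finite closed refinement of the original
cover with multiplicity at most $3$. Hence $\dim(\overline Y\times[0,1])\leq2$,
and so $\dim\overline Y\leq1$.

Now apply ($*$) with $\theta=1/2$ and $\tau<1/2$, and restrict the coloring to
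$Y\times\{0\}$. The sets on which the continuous extensions of the distances to
the three colors are less than $\tau/3$ form an open cover of $\overline Y$. Since
$\dim\overline Y\leq1$, this cover has a refinement made of two finite families
of pairwise disjoint closed sets. For some $\tau'\in(0,\tau/3)$, the traces on $Y$
of distinct members of one family are more than $\tau'$ apart.

Color each point of $Y$ by a family that covers it. A monochromatic $\tau'$-chain
stays in one member. It therefore follows, within $\tau/3$, a monochromatic
$\tau$-chain of the three-coloring, and so its diameter is less than $1$. On the
$k$-th copy of $\partial X$, this is (D) at scale $\tau'e^{-\nu k}$, with constant
$1/\tau'$. Property (D) at all scales follows.
\end{proof}

\begin{proposition}\label{prop:twist}
Let $G$ be a group of isometries of $X$ generated by elements $T_i$,
$i\in\mathbb Z/m$, with $[T_i,T_{i+1}]=1$. Suppose that the orbit map is a
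quasi-isometry for the word metric given by all the powers of the $T_i$. Suppose
that there are quasiconvex subsets $W_i\subset X$, with $W_i$ fixed pointwise by
$T_i$ and invariant under $T_{i\pm1}$, and a point $\mu\in\partial X$, such that
the following hold whenever $i=j\pm1$.
\begin{enumerate}
\item Given $x,y\in X$ and $R$, there are only finitely many $a$ such that, for
some $b$, the point $T_j^aT_i^bx$ is joined to $y$ by a path of length at most
$R$ that stays at distance more than $1$ from $W_j$.
\item There is a path $\gamma_{ij}$ in $\partial X\setminus\partial W_j$ from
$\mu$ to a point of $\partial W_i$.
\end{enumerate}
Then $\partial X$ satisfies {\rm (A)}.
\end{proposition}

\begin{proof}
Below, $C$ denotes constants that depend only on these data. We first show that
there is $k$ such that, for each $z\in X\cup\partial X$ and for all but finitely
many $a$,
\begin{equation}\label{eq:escape}
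(T_j^aT_i^b\xi\,|\,z)_o\leq k\qquad\text{for all }b\in\mathbb Z
\text{ and all }\xi\in\gamma_{ij}.
\end{equation}
The elements $h=T_j^aT_i^b$ move $o$ by a bounded amount. So there is $R\geq1$
such that $(h\xi|z)_o>u+R$ implies $d(h(\xi(u)),z(u))\leq R$, for every $u$. The
path $\gamma_{ij}$ is compact and misses $\partial W_j$. We can therefore fix $u$
so that all the points $\xi(u)$, $\xi\in\gamma_{ij}$, are at distance more than
$10R$ from $W_j$. If $R$ was chosen large enough, compactness also shows that
these points lie within $R$ of a finite set. Put $k=u+R$. If \eqref{eq:escape}
fails for $a$, then for some $b$ and some $x$ in that finite set, $hx$ is joined
to $z(u)$ by a path of length at most $2R$ that stays far from $W_j$. By (1),
this happens for only finitely many $a$.

Let $F\subset X\cup\partial X$ be finite and let $h\in G$. Call a path in
$\partial X$ {\it good at $h$} if $(\zeta|z)_{ho}\leq k$ for all of its points
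$\zeta$ and all $z\in F$. Call $hT_i^a\mu$ an {\it $h$-point} if $|a|$ is so large
that \eqref{eq:escape} holds for this exponent, for all pairs of consecutive
indices and all $z\in h^{-1}F$.

The terminal point of $\gamma_{ij}$ is fixed by $T_i$. Hence
$hT_j^a(\gamma_{ij}\cup T_i^b\gamma_{ij})$ joins $hT_j^a\mu$ to $hT_j^aT_i^b\mu$,
and it is good at $h$ when $|a|$ is large. Symmetrically,
$hT_i^b(\gamma_{ji}\cup T_j^a\gamma_{ji})$ joins $hT_i^b\mu$ to the same point,
and it is good at $h$ when $|b|$ is large. It follows that any two $h$-points are
joined by a path that is good at $h$ and consists of at most $4m$ translates of
the paths $\gamma_{ij}$. Moreover, if $h'=hT_i^l$, then
$hT_i^a\mu=h'T_i^{a-l}\mu$ is both an $h$-point and an $h'$-point when $|a|$ is
large.

Now let $\xi,\xi'\in\partial X$ and $u\geq1$, and assume that $o\in F$. Choose
$h,h'\in G$ with $ho$ near $\xi(u)$ and $h'o$ near $\xi'(u)$. Following a word of
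length at most $Cu$ from $h$ to $h'$, we obtain a path from an $h$-point
$\zeta_0$ to an $h'$-point $\zeta_1$ with these properties.
\begin{enumerate}[(a)]
\item Every point $\zeta$ of the path satisfies $(\zeta|z)_o\leq Cu$ for all
$z\in F$.
\item We have $(\zeta_0|\xi)_o\geq u-C$ and $(\zeta_1|\xi')_o\geq u-C$. This is
because $(\zeta_0|o)_{ho}\leq k$ and $(\zeta_1|o)_{h'o}\leq k$.
\item For every $u'$, the path contains a sequence of at most $N(u,u')$ points
from $\zeta_0$ to $\zeta_1$ in which consecutive points have Gromov product at
least $u'$. This is because the path consists of at most $Cu$ translates of
finitely many fixed paths, by isometries that move $o$ by at most $Cu$.
\end{enumerate}
By translation, the same holds with any point of $Go$ as the base point.

Finally, let $d(\xi,\xi')\leq r$. Choose $o'\in Go$ near the ray from $o$ to $\xi$,
with $e^{-\nu d(o,o')}$ comparable to $r$. Then $(\xi|o)_{o'}$ and
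$(\xi'|o)_{o'}$ are at most $C$. Apply (a), (b) and (c) at the base point $o'$,
with the finite set $F\cup\{o,o'\}$. Up to a bounded error,
\[(\zeta|\zeta')_o=d(o,o')+(\zeta|\zeta')_{o'}-(\zeta|o)_{o'}-(\zeta'|o)_{o'} .\]
By (a), the path lies in $B(\xi,r/c)$ and stays at distance at least $cr$ from
$F\cap\partial X$, where $c>0$ depends only on $u$. By (b) and hyperbolicity,
$(\zeta_0|o)_{o'}$ and $(\zeta_1|o)_{o'}$ are at most $C$ when $u$ is large. So
the endpoints of the path are within $Ce^{-\nu u}r$ of $\xi$ and $\xi'$. Given
$\eta$, we choose $u$ with $Ce^{-\nu u}\leq\eta$. Given $\varepsilon$, property
(c) then provides the required chain.
\end{proof}

\section{Proof of Theorem \ref{th:main}}

The hyperelliptic involution identifies the pants graph of the torus with two
punctures with that of the sphere with five punctures (see \cite{Margalit}). So
from now on $S$ is the sphere with five punctures.

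The spaces $P(S)$ and $I_m$ are geodesic and hyperbolic. They have cobounded
isometry groups and infinite boundaries, so they satisfy the assumption on rays
in Theorem \ref{th:BS}. Their boundaries are bounded and complete \cite{BS}. They
are separable, since the spaces are countable complexes. By Theorems
\ref{th:uniform} and \ref{th:BS}, it suffices to verify the hypotheses of Lemma
\ref{lem:dim} and Proposition \ref{prop:twist} for both spaces.

\begin{lemma}\label{lem:building}
The boundary of $I_m$ is a uniform N\"obeling curve.
\end{lemma}

\begin{proof}
By a theorem of Dymara and Schick \cite{DS}, the asymptotic dimension of a
building equals that of its apartments. Here these are hyperbolic planes, so
$\asdim I_m=2$, and Lemma \ref{lem:dim} gives (D).

Let $G=A_m$, and let $W_j$ be the wall through the $j$-th side of the base
polygon. It is a convex tree, fixed pointwise by $T_j$. The components of its
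complement are permuted freely by $\langle T_j\rangle$, and each of them is
preserved by $T_{j\pm1}$. This gives condition (1) of Proposition
\ref{prop:twist}.

Fix an apartment containing the base polygon. It meets each $W_j$ in a line
$\ell_j$, and $\ell_i$ crosses $\ell_j$ when $i=j\pm1$. Let $\mu$ be a point on
the boundary circle of the apartment that is not an endpoint of any $\ell_j$. The
open arc of this circle that contains $\mu$ and is bounded by the endpoints of
$\ell_j$ also contains an endpoint of $\ell_i$. This gives (2).
\end{proof}

\begin{lemma}\label{lem:pantsA}
The boundary of $P(S)$ satisfies {\rm (A)}.
\end{lemma}

\begin{proof}
Place the punctures on a circle. The five curves that surround two consecutive
punctures can be numbered $\alpha_i$, $i\in\mathbb Z/5$, so that $\alpha_i$ is
disjoint from $\alpha_{i+1}$. Let $T_i$ be the half twist about $\alpha_i$. These
half twists generate $G=\Mod(S)$. As noted in the introduction, the orbit map is a
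quasi-isometry for the word metric given by their powers.

Let $W_i$ be the Farey graph spanned by the pants decompositions that contain
$\alpha_i$. It is fixed pointwise by $T_i$ and invariant under $T_{i\pm1}$. We use
the subsurface projections of Masur and Minsky \cite{MM}. The projection to the
four-holed sphere bounded by $\alpha_i$ is a coarsely Lipschitz retraction
$P(S)\to W_i$, so $W_i$ is quasiconvex. This retraction is bounded on
$W_{i\pm1}$, because $\alpha_{i\pm1}$ lies in that four-holed sphere. Hence
$\partial W_i$ is disjoint from $\partial W_{i\pm1}$.

Let $i=j\pm1$. Every vertex outside $W_j$ crosses $\alpha_j$. So the projection to
the annulus about $\alpha_j$ is uniformly coarsely Lipschitz along paths that
avoid $W_j$. On the curve complex of this annulus, $T_j$ acts as a coarse
translation. The half twist $T_i$ acts on it with bounded orbits, since it fixes a
curve that crosses $\alpha_j$. This gives condition (1) of Proposition
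\ref{prop:twist}.

For (2), consider the natural map from $P(S)$ to the curve complex $C(S)$. It is
coarsely Lipschitz and coarsely onto. By the theory of hierarchies
\cite[\S8]{MM}, it sends geodesics uniformly close to geodesics. By a theorem of
Dowdall and Taylor \cite[Theorem 3.2]{DT}, such a map identifies $\partial C(S)$
homeomorphically with the set $\mathcal E\subset\partial P(S)$ of endpoints of
the rays whose image in $C(S)$ is unbounded. The set $\mathcal E$ is $G$-invariant
and disjoint from every $\partial W_j$. The boundary $\partial C(S)$ is the space
of ending laminations \cite{Klarreich}, which is path connected by a theorem of
Gabai \cite{Gabai}.

Fix $\mu\in\mathcal E$. Let $\phi$ be pseudo-Anosov on the four-holed sphere
bounded by $\alpha_i$. It acts loxodromically on $P(S)$, with both fixed points
in $\partial W_i$. Choose a path $\gamma$ in $\mathcal E$ from $\mu$ to $\phi\mu$.
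Since $\gamma$ is compact and misses the repelling point, the paths
$\phi^l\gamma$ converge uniformly to the attracting point as $l\to+\infty$. Their
concatenation, completed by that point, is the required path $\gamma_{ij}$.
\end{proof}

\begin{lemma}\label{lem:pantsD}
We have $\asdim P(S)\leq2$.
\end{lemma}

\begin{proof}
Choose finitely many Dehn twists that generate $\PMod(S)$ and represent all its
conjugacy classes of twists. Let $|\cdot|$ be the word length given by their
powers, and let $d$ be the associated metric. Then $(\PMod(S),d)$ is
quasi-isometric to $P(S)$. Forgetting a puncture gives the Birman exact sequence
\[1\to F\to\PMod(S)\to\PMod(S')\to1,\]
where $S'$ is the sphere with four punctures and $F=\pi_1(S')$ is free of rank
$3$.

With the quotient metric, $\PMod(S')$ is quasi-isometric to the Farey graph, so it
has asymptotic dimension $1$. The preimage of a ball of radius $R$ is the
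$R$-neighborhood of a coset of $F$. The Hurewicz theorem of Bell and Dranishnikov
\cite{BD} applies to a Lipschitz map from a geodesic space for which the preimages
of the $R$-balls have asymptotic dimension at most $k$, uniformly for each $R$. It
says that the asymptotic dimension of the source exceeds that of the target by at
most $k$. So it suffices to show that $\asdim(F,d)\leq1$.

Fix a basis of $F$, with its Cayley tree. Let $\Sigma_k$ be the set of elements of
$F$ all of whose prefixes, as reduced words, satisfy $|\cdot|\leq k$. A geodesic
in a tree is contained in every path with the same endpoints. Hence
$\Sigma_k\Sigma_l\subset\Sigma_{k+l}$.

Let $T$ be one of the chosen twists. Let $w\in F$ be a simple loop freely
homotopic in $S'$ to the twisting curve. Pushing the forgotten puncture along $w$
is a product of at most two commuting twists or their inverses. So $|w^l|$ is
bounded independently of $l$, and all the powers $w^l$ lie in one set $\Sigma_k$.
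For a basis letter $x$ or its inverse, the loop $T^lxT^{-l}$ is obtained by
inserting $l$ turns around the twisting curve at each crossing. Thus
\[T^lxT^{-l}=x_0w^{\pm l}x_1\cdots w^{\pm l}x_q ,\]
where the $x_i\in F$ do not depend on $l$. All these elements therefore lie in
one set $\Sigma_c$, and we may assume that it also contains the basis.

Conjugating the prefixes of a word one at a time gives
$T^l\Sigma_kT^{-l}\subset\Sigma_{k+c+2}$. By induction,
$hxh^{-1}\in\Sigma_{c+(c+2)|h|}$ for every $h\in\PMod(S)$ and every basis letter
$x$. If $h\in F$, we can choose $x$ so that the word $hxh^{-1}$ is reduced, and
then $h\in\Sigma_{c+(c+2)|h|}$. Consequently, for each $R$ there is $R'$ such that
the tree geodesic between two elements at $d$-distance at most $R$ has
$d$-diameter at most $R'$.

Along each tree geodesic from the identity, mark {\it stops} as follows. The
identity is a stop, and the next stop is the first vertex at $d$-distance more
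than $R'$ from the previous one. Color $h$ by the parity of the number $N(h)$ of
stops on $[1,h]$.

Suppose that $d(h,h')\leq R$, and let $b$ be the point where $[1,h]$ and $[1,h']$
diverge. Each of $[b,h]$ and $[b,h']$ contains at most one stop, so $N(h)$ and
$N(h')$ belong to $\{N(b),N(b)+1\}$. If $h$ and $h'$ have the same color, then
$N(h)=N(h')$, and they have the same next-to-last stop, which we take to be the
identity when $N(h)=1$. Every vertex is within $2R'+c$ of its next-to-last stop.
So the monochromatic $R$-chains have uniformly bounded diameter, and
$\asdim(F,d)\leq1$.
\end{proof}

By Lemmas \ref{lem:dim}, \ref{lem:pantsA} and \ref{lem:pantsD}, the boundary of
$P(S)$ is a uniform N\"obeling curve. By Lemma \ref{lem:building} and Theorem
\ref{th:uniform}, there is a power quasisymmetry from it to $\partial I_m$.
Theorem \ref{th:BS} now shows that $P(S)$ is quasi-isometric to $I_m$. This
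completes the proof of Theorem \ref{th:main}. \qed

\end{document}
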